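\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}{Fact}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Build}{\textsc{Build}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\val}{\mathrm{val}}

\title{\bf Broadcasting in General Networks within a Factor of
$(\log n)^{2/3+o(1)}$ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Minimum-time broadcasting and multicasting in arbitrary undirected networks are
studied under the telephone model and the postal model. For $k$ terminals, the
best approximation ratio known in polynomial time has been
$O(\log k/\log\log k)$ since 2003. We give a randomized polynomial-time
algorithm with ratio $(\log k)^{2/3+o(1)}$ for both models.
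\end{abstract}

\section{Introduction}

We consider broadcasting in a connected undirected network $G=(V,E)$ with $n$
vertices and arbitrary topology. In the \emph{postal model}, every edge $uv$ has
a transmission time $w_{u,v}\ge0$, and setting up a connection takes time
$\rho>0$. If $u$ obtains the message at time $t$ and then calls its neighbors
$v_1,v_2,\ldots$ in this order, $v_j$ obtains it at time $t+j\rho+w_{u,v_j}$.
The \emph{telephone model} is the case $\rho=1$, $w\equiv0$. Given a source
$v_0$ and a set $K\subseteq V-\{v_0\}$ of $k$ \emph{terminals}, the
\emph{multicast problem} asks for a schedule that informs all terminals as early
as possible. Its optimum is denoted by $\OPT$. \emph{Broadcasting} is the case
$K=V-\{v_0\}$.

On trees, broadcast times and broadcast centers can be computed in linear
time~\cite{SCH,SLL}. Tsou, Lin and Chen~\cite{TLC} allowed each weight to vary
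in an interval and found a minmax-regret broadcast center of a tree in
$O(n\log n\log\log n)$ time. As they point out, on a general network the problem
is NP-hard even when all weights are known~\cite{SCH}. The basic question for
general networks is therefore how closely $\OPT$ can be approached in polynomial
time.

For telephone broadcasting, Kortsarz and Peleg~\cite{KP} obtained schedules of
length $O(\OPT+\sqrt n)$, and Ravi~\cite{Ravi} obtained the ratio
$O(\log^2n/\log\log n)$. Bar-Noy, Guha, Naor and Schieber~\cite{BGNS} achieved
$O(\log k)$ for multicast, even in a heterogeneous postal model. In 2003, Elkin
and Kortsarz~\cite{EK06} reached $O(\log k/\log\log k)$ in the telephone model.
They also showed that a ratio below $3$ is NP-hard to achieve~\cite{EK05}. Their
upper bound is still quoted as the best one in 2026~\cite{FH,KS}. Recent progress
concerns restricted graph classes~\cite{AKSS,BHKS} and directed
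networks~\cite{KS}.

In this paper, we lower the exponent of the logarithm from $1$ to $2/3+o(1)$.
Table~\ref{tab} compares the results.

\begin{table}[htb]
\caption{Polynomial-time approximation ratios on general undirected networks.}
\label{tab}
\medskip\centering\small
\renewcommand\arraystretch{1.25}
\begin{tabular}{l|ll}
\hline
 & problem & ratio\\ \hline\hline
Ravi~\cite{Ravi} & telephone broadcast & $O(\log^2n/\log\log n)$\\
Bar-Noy et al.~\cite{BGNS} & telephone and postal multicast & $O(\log k)$\\
Elkin and Kortsarz~\cite{EK06} & telephone multicast & $O(\log k/\log\log k)$\\
this paper (randomized) & telephone and postal multicast & $(\log k)^{2/3+o(1)}$\\
\hline
\end{tabular}
\end{table}

The algorithms of~\cite{BGNS,EK06} work in phases. A phase costs $O(\OPT)$
rounds, collects the remaining terminals into groups, and keeps one terminal of
each group. Their groups have about $2$ and about $\OPT$ members, respectively.
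Our groups have $2^g$ members, with $g$ up to $(\log k)^{1/3}$. Such a group
consists of a short core, where all the branching happens, and long unbranched
paths from the core to the members. The long paths are paid for once per phase,
and only the core pays for each of the $g$ doublings. Short cores exist because
an optimal schedule cannot spend a long time on every doubling. We search for
them by a recursion of depth $g$. The recursion runs in polynomial time because
each call is confined to one set of a suitable neighborhood cover.

This method informs most of the terminals, but not all. Repeating it
$\Theta(\log k)$ times would cost more than it gains. We therefore prove a
separate result: if each terminal is informed by half of about $\log k$ given
schedules, these schedules can be combined into one at the loss of a factor
$(\log k)^{o(1)}$.

Several tools come from earlier work. Choosing a group's representative with
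probability proportional to its weight is due to Meyerson, Munagala and
Plotkin~\cite{MMP}. Our recursion is modeled on recursive greedy
algorithms~\cite{CP}, and its tolls on the exponential penalties
of~\cite{AAFPW}. Kamali and Seyed-Javadi~\cite{KS} combined these two devices for
directed multicast. The covers are a variant of those of Awerbuch and
Peleg~\cite{AP}, with a stopping rule in the spirit of Seymour~\cite{Seymour}.
Pairing terminals along a tree and rounding the resulting paths is
from~\cite{Ravi,BGNS}.

Section~\ref{sec:pre} collects notation and tools. Section~\ref{sec:alg} presents
the algorithm and states the main theorem. Section~\ref{sec:cor} proves the
approximation ratio, Section~\ref{sec:time} bounds the running time, and
Section~\ref{sec:con} lists open questions.

\section{Preliminaries}\label{sec:pre}

Logarithms are binary, and $L=\lceil\log k\rceil$. We assume that $k$ exceeds a
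large constant, since otherwise Lemma~\ref{lem:ek} gives a constant ratio. By
Lemma~\ref{lem:postal} below, it suffices to treat the telephone model.

A \emph{schedule} is a sequence of rounds, in each of which every informed vertex
may call one neighbor. We let a vertex receive any number of calls. This is
harmless, because all calls to a vertex except the first can be deleted. If we
also delete the vertices that lead to no terminal, we obtain the \emph{tree of
the schedule}, rooted at $v_0$. In this tree, every internal vertex has one
\emph{heavy} edge, going to a child whose subtree has the most terminals. The
other edges are \emph{light}. A path from the root contains at most $L$ light
edges. The number of informed vertices at most doubles in a round, so
$\OPT\ge L$.

\begin{lemma}[\cite{EK06}]\label{lem:ek}
There is a polynomial-time algorithm that informs any $k'$ terminals in
$O(H(1+\log k'/\log H))$ rounds, for every upper bound $H\ge2$ on their optimum.
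\end{lemma}

\begin{lemma}[\cite{LMR94,LMR99}]\label{lem:route}
Suppose that simple paths with at most $D$ edges each are given, and every vertex
lies on at most $C$ of them. In randomized polynomial time, one can find a
schedule of $O(C+D)$ rounds that carries the message across every path that has
an informed end.
\end{lemma}

The cited papers give the bound $O(C+D)$ for packet routing with edge congestion.
To obtain Lemma~\ref{lem:route}, send a packet in each direction of each path,
and replace every vertex $v$ by an arc that all packets visiting $v$ must cross.
When a packet crosses this arc, $v$ calls the next vertex of its path.

\begin{lemma}[\cite{KLRTVV}]\label{lem:round}
Suppose that each of several clients has a probability distribution on paths with
at most $D$ vertices, and that the expected total number of paths through any
vertex is at most $C$. In polynomial time, one can give each client a path from
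its distribution so that every vertex lies on at most $C+D$ chosen paths.
\end{lemma}

This is the rounding theorem of Karp et al., applied to the matrix in which the
column of a path has the entry $1$ for each of its vertices and $-D$ for its
client.

\begin{lemma}\label{lem:cover}
Suppose $X\subseteq V$, the edges have positive lengths, $\Delta>0$, and $g\ge1$
is an integer. In polynomial time, one can find a family $\mathcal C$ of subsets
of $X$ such that
\begin{itemize}
\item[(a)] every subgraph of $G[X]$ whose own diameter is at most $\Delta$ lies
in some $C\in\mathcal C$;
\item[(b)] every $G[C]$ has diameter at most $2(\log g+2)\Delta$;
\item[(c)] $\sum_{C\in\mathcal C}|C|^2\le n^{1/g}|X|^2$.
\end{itemize}
\end{lemma}
\begin{proof}
Start with $X'=X$. While $X'\neq\emptyset$, pick a vertex of $X'$ and let $N_i$
be the ball of radius $i\Delta$ around it in $G[X']$. Take the least $i\ge0$ with
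$|N_{i+1}|^2\le n^{1/g}|X||N_i|$. Add $N_{i+1}$ to $\mathcal C$ and delete $N_i$
from $X'$.

The deleted sets partition $X$, which gives (c). When a subgraph of diameter at
most $\Delta$ first loses a vertex, it lies in the current $N_{i+1}$. This gives
(a). For (b), put $u_h=\log(|X|/|N_h|)\ge0$. For all $h<i$ we have
$u_h>2u_{h+1}+(\log n)/g$. So if $i\ge1$, then
$\log n\ge u_0>2^{i-1}(\log n)/g$. Hence $i\le\log g+1$.
\end{proof}

\begin{lemma}\label{lem:postal}
A polynomial-time $\alpha$-approximation for telephone multicast with $k$
terminals yields a polynomial-time $2\alpha$-approximation for postal multicast
with $k$ terminals.
\end{lemma}
\begin{proof}
Take a shortest-path tree from $v_0$ to $K$ for the lengths $\rho+w_{u,v}$. Its
depth $D$ is at most $\OPT$. It has at most $k$ leaves, so it is informed by time
$D+k\rho$. If $D\ge k\rho$, we output this tree.

Otherwise $\OPT\le2k\rho$, and we may delete all edges with $w_{u,v}>2k\rho$.
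Subdivide each remaining edge by $\lfloor w_{u,v}/\rho\rfloor$ new vertices. The
new graph has polynomial size. In a tree with given calling orders, reaching the
$j$-th child $v$ of $u$ takes $j+\lfloor w_{u,v}/\rho\rfloor$ telephone rounds.
The postal time $j\rho+w_{u,v}$ is between $\rho$ and $2\rho$ times this number.
\end{proof}

\section{Finding a fast multicast schedule}\label{sec:alg}

Fix an integer $H$ with $\OPT\le H\le2^{L^{1/3}}$. Larger values of $\OPT$ will
be handled by Lemma~\ref{lem:ek}. Put
\[
B=2^{\lceil\sqrt{\log L}\,\rceil},\qquad
J=\max\{j\mid B^j\le L^{1/3}\},\qquad M=H^5 .
\]
For each \emph{scale} $j\in\{0,\ldots,J\}$, put $g_j=B^j$ and
$\ell_j=\lceil(H+1)/g_j^2\rceil$. Finally, put
\[
Y=\Bigl\lceil 1+\frac{2L}{g_J}+\sum_{j<J}g_{j+1}^2
\Bigl(1+\frac{g_{j+1}+2\log M}{g_j}\Bigr)\Bigr\rceil,\qquad
P=32\cdot24^{J+1}(J+1)\,Y .
\]
We have $L^{1/3}/B<g_J\le L^{1/3}$, $\log M\le5L^{1/3}$ and $J\le\sqrt{\log L}$.
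Hence $Y=O(BL^{2/3})$ and
\begin{equation}\label{eq:P}
P=L^{2/3}\cdot2^{O(\sqrt{\log L})}.
\end{equation}

We first show how to inform most of the terminals, in a weighted sense. Every
terminal $z$ is given an initial \emph{mass} $\mu_0(z)\in\{0\}\cup[1,\infty)$,
and the total mass $W$ satisfies $1\le W\le8k$. Mass is moved between terminals
during the algorithm. A terminal with positive current mass $\mu(z)$ is a
\emph{representative}. It has \emph{class} $a$ if $2^a\le\mu(z)<2^{a+1}$, and it
is \emph{finished} if $2^{a+1}M>W$. There are at most $2L$ classes and at most
$2M$ finished representatives.

A \emph{phase of scale $j$}, defined below, forms disjoint \emph{groups}. Each
group consists of $2^{g_j}$ unfinished representatives of one class. The phase
also yields a \emph{group schedule}, which informs every group that already has
an informed member. Algorithm~\ref{alg:main} runs $P$ phases.

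\begin{algorithm}[htb]
\caption{Informing most of the mass}\label{alg:main}
\begin{algorithmic}[1]
\State $\mu\gets\mu_0$;
\For{$t=1,\ldots,P$}
\State draw $j\in\{0,\ldots,J\}$ uniformly and run a phase of scale $j$;
\State independently in each group, draw one member with probability
proportional to $\mu$,
\Statex \hspace{\algorithmicindent}and move the whole mass of the group to it;
\EndFor
\State \textbf{if} the finished representatives hold less than $7W/8$
\textbf{then} report failure;
\State \Return the schedule of Lemma~\ref{lem:ek} for the finished
representatives, followed by the group schedules of phases $P,P-1,\ldots,1$.
\end{algorithmic}
\end{algorithm}

We now define a phase of scale $j$. Write $g=g_j$ and $\ell=\ell_j$, and put
\[
\Lambda=16(\log g+2)\ell,\qquad c=\lceil12g\Lambda\rceil,\qquad
\delta=\max\{1,\ell/L\}.
\]
The phase stores paths at levels $0,1,\ldots,g$. The paths of level $0$ are
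called \emph{links}. The \emph{$i$-load} of a vertex is the number of stored
paths of level $i$ that contain it. For $i\ge1$, the \emph{toll} of $v$ is
\[
\theta_i(v)=\begin{cases}
1&\text{if the $i$-load of $v$ is less than $c$,}\\
2^{h-1}\delta&\text{if it lies in $[hc,(h+1)c)$ for an integer $h\ge1$.}
\end{cases}
\]
The \emph{$i$-length} of an edge $uv$ is $\theta_i(u)+\theta_i(v)$.

The procedure $\Build_a(i,X)$ in Algorithm~\ref{alg:build} either fails and
changes nothing, or it joins $2^i$ representatives of class $a$ and returns a
vertex of $X$, called their \emph{anchor}. At the start of the phase, no path is
stored and all representatives are unused. The phase goes through the classes in
\emph{decreasing} order. For class $a$, it calls $\Build_a(g,V)$ until a call
fails. Every successful call yields one group.

\begin{algorithm}[htb]
\caption{$\Build_a(i,X)$}\label{alg:build}
\begin{algorithmic}[1]
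\If{$i=0$}
\State search for a simple path of at most $H$ edges in $G$, from $X$ to an
unused unfinished
\Statex \hspace{\algorithmicindent}representative $z$ of class $a$, whose
vertices all have $0$-load at most $H$;
\State \textbf{if} there is none \textbf{then} fail;
\State store the path as a link, mark $z$ used, and \Return its first vertex;
\EndIf
\State compute the family $\mathcal C$ of Lemma~\ref{lem:cover} for $X$, the
$i$-lengths, $\Delta=8\ell$ and $g$;
\For{each $C\in\mathcal C$}
\State $x\gets\Build_a(i-1,C)$; \quad $y\gets\Build_a(i-1,C)$;
\If{both calls succeeded}
\State if $x\ne y$, store at level $i$ an $x$-to-$y$ path of least $i$-length in
$G[C]$;
\State \Return $x$;
\EndIf
\State undo the effects of both calls;
\EndFor
\State fail.
\end{algorithmic}
\end{algorithm}

The two recursive calls do not change the tolls of level $i$. So, by
Lemma~\ref{lem:cover}(b), a path of level $i\ge1$ has $i$-length at most
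$\Lambda$ at the moment it is stored.

To inform all terminals, we run Algorithm~\ref{alg:main} repeatedly, shifting the
initial mass toward the terminals that have been missed most often. We then
combine the resulting schedules by the procedure of Section~\ref{sec:f4}. The
next two sections prove our main result.

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm for multicast in undirected
networks, under the telephone model or the postal model, that always outputs a
valid schedule. With probability at least $1-1/n$, the length of this schedule is
at most
\[
(\log k)^{2/3}\cdot\exp\bigl(O(\sqrt{\log\log k\cdot\log\log\log k}\,)\bigr)\cdot\OPT
\;=\;(\log k)^{2/3+o(1)}\cdot\OPT .
\]
\end{theorem}

\begin{corollary}
Suppose that each weight is only known to lie in an interval
$[w^-_{u,v},w^+_{u,v}]$. In randomized polynomial time, one can fix a center, a
spanning tree and calling orders whose worst-case broadcast time is within a
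factor $(\log n)^{2/3+o(1)}$ of the best possible.
\end{corollary}
\begin{proof}
For a fixed tree and fixed orders, the broadcast time is nondecreasing in every
weight. So it suffices to apply Theorem~\ref{thm:main} to the weights $w^+$, with
every vertex as the source, and to keep the best result.
\end{proof}

\section{Correctness}\label{section:correctness}\label{sec:cor}

The proof rests on four facts. We state them first and derive the approximation
ratio from them.

\begin{fact}\label{f1}
Every phase has a group schedule of $O(H\log^2L)$ rounds.
\end{fact}

The second fact compares a phase with the tree $T^*$ of a fixed optimal schedule.
Let $\tau(v)\le H$ be the round in which $v$ is informed in $T^*$, with
$\tau(v_0)=0$. Let $\omega(v)$ be the total \emph{initial} mass in the subtree of
$v$.

Call $v$ \emph{$a$-small} if $\omega(v)<2^a/M$. If a terminal $z$ is $a$-small,
its \emph{base} $b_a(z)$ is the highest $a$-small vertex on the path from $v_0$
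to $z$. Otherwise $b_a(z)=z$. A representative $z$ of class $a$ is
\emph{crowded} if $b_a(z')=b_a(z)$ for another representative $z'$ of class $a$.

Deleting from $T^*$ all edges $uv$ with
$\lfloor\tau(u)/\ell_j\rfloor\neq\lfloor\tau(v)/\ell_j\rfloor$ leaves
vertex-disjoint subtrees, called \emph{$j$-blocks}. A path from the root meets at
most $g_j^2$ of them. For a block $Q$, let $\omega^+(Q)$ be the value of $\omega$
at the parent of the top vertex of $Q$. If $v_0\in Q$, let $\omega^+(Q)=W$.

An unfinished representative $z$ of class $a$ is \emph{$j$-dense} if the
$j$-block $Q$ containing $b_a(z)$ satisfies
\begin{equation}\label{eq:rich}
\omega^+(Q)\ge2^{a+g_j}M .
\end{equation}
Otherwise it is \emph{$j$-sparse}. The only $0$-block is $T^*$ itself, so every
unfinished representative is $0$-dense.

\begin{fact}\label{f2}
Let $p_j$ be the current mass of the $j$-dense representatives, and let $\chi$ be
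that of the crowded ones. A phase of scale $j$ forms groups of total mass at
least $(p_j-\chi-24W/H^2)/12$.
\end{fact}

\begin{fact}\label{f3}
Algorithm~\ref{alg:main} reports failure with probability at most $1/2$.
\end{fact}

\begin{fact}\label{f4}
Let $\beta\ge2$ and $d\ge1$ be integers, let $R=\beta^d$, and suppose that
$\nu=\lceil\log(16RL)\rceil$ is at most $\beta$. Given $R$ schedules of at most
$T$ rounds such that each terminal is informed by at least $R/2$ of them, one can
construct a schedule that informs all terminals in
$O(\beta^2(3\nu)^d\log R)\cdot T$ rounds.
\end{fact}

We now derive the ratio in Theorem~\ref{thm:main}. Let $H$ be the power of two
with $\OPT\le H<2\,\OPT$. If $H>2^{L^{1/3}}$, then Lemma~\ref{lem:ek} gives
$O(L^{2/3}H)$ rounds. So assume $H\le2^{L^{1/3}}$.

A successful run of Algorithm~\ref{alg:main} informs every terminal whose initial
mass ends up at a finished representative. The first part of its schedule takes
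$O(H)$ rounds, because there are at most $2H^5$ finished representatives. By
Fact~\ref{f1} and (\ref{eq:P}), the whole schedule has length at most
\[
T=L^{2/3}\cdot2^{O(\sqrt{\log L})}\cdot H .
\]

Suppose that arbitrary positive priorities are assigned to the terminals. Scale
them to have sum $8k$, replace those below $1$ by $0$, and use the result as
$\mu_0$. A successful run then informs at least $(7/8)^2>3/4$ of the total
priority. By Fact~\ref{f3}, such a run is found by repetition.

Let $\beta=\lceil\exp\sqrt{\ln L\cdot\ln\ln L}\,\rceil$, and let $R=\beta^d$ be
the least power of $\beta$ that is at least $6L$. Start with all priorities equal
to $1$. Compute $R$ schedules in turn, each informing $3/4$ of the current
priority, and after each one halve the priorities of the terminals it informs.
The total priority shrinks by a factor of at most $5/8$ each time. So a terminal
informed by exactly $h$ schedules satisfies $2^{-h}\le k(5/8)^R$, which gives
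$h\ge R\log(8/5)-L\ge R/2$.

We have $\nu=O(\log L)\le\beta$ and $d=O(\sqrt{\log L/\log\log L})$. Hence
Fact~\ref{f4} applies and loses a factor $\exp(O(\sqrt{\log L\cdot\log\log L}))$.
This is the ratio claimed in Theorem~\ref{thm:main}.

\subsection{Proof of Fact~\ref{f1}}

Apply Lemma~\ref{lem:route} to the stored paths of levels
$0,1,\ldots,g,g-1,\ldots,0$, in this order. Consider a successful call of level
$i\ge1$ with an informed member. By induction, both anchors $x$ and $y$ of its
subcalls are informed after the first visit to level $i$. The descending steps
then inform all anchors and all members of the group.

Links have at most $H$ edges, and the $0$-loads are at most $H+1$. A path of
level $i\ge1$ has at most $\Lambda$ edges, and its vertices have toll at most
$\Lambda$ when it is stored. Since $\Lambda/\delta\le16(\log g+2)L$, all
$i$-loads are $O(c\log L)$. The number of rounds is therefore
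\[
O\bigl(H+g(c\log L+\Lambda)\bigr)=O(H+g^2\ell\log^2L)=O(H\log^2L).
\]
The last step uses $g^2\le L\le H$. \qed

\subsection{Proof of Fact~\ref{f2}}

In this subsection, a block is a $j$-block. For $i\ge1$, let $\psi_i(v)$ be $1/c$
times the sum of the tolls that $v$ had when the stored paths of level $i$
through $v$ were added. Storing a path of level $i$ increases $\sum_v\psi_i(v)$
by at most $\Lambda/c$. For a subtree $F$, write
$\psi_i(F)=\sum_{v\in F}\psi_i(v)$.

\begin{lemma}\label{lem:cut}
Let $F$ be a subtree of a block, and let $i\ge1$. At any moment, one can delete
at most $4\psi_i(F)$ edges of $F$ so that every remaining component has diameter
at most $8\ell$ in the $i$-lengths.
\end{lemma}
\begin{proof}
For an edge $e$ from $u$ to its child $v$, let $\sigma(e)=\tau(v)-\tau(u)$ if $e$
is heavy, and $\sigma(e)=\max\{\tau(v)-\tau(u),\delta\}$ if $e$ is light. Along a
path in a block, the differences of $\tau$ sum to at most $2\ell$. The path has
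at most $2L$ light edges, and each adds at most $\ell/L$. So $\sigma$ sums to at
most $4\ell$ along the path.

Delete $e$ if one of its ends has toll greater than $\sigma(e)$. Every remaining
edge has $i$-length at most $2\sigma(e)$, which gives the diameter bound. It
remains to show that a vertex $v$ causes at most $4\psi_i(v)$ deletions.
\begin{itemize}
\item If its load is below $c$, its toll is $1$ and it causes none.
\item If its load is in $[c,2c)$, its toll is $\delta$. It can only cause the
deletion of its at most two heavy edges, and $\psi_i(v)\ge1$.
\item If its load is at least $2c$, then $\psi_i(v)\ge\theta_i(v)/2$. The
children of $v$ have distinct values of $\tau$, so fewer than $\theta_i(v)$ child
edges have $\sigma(e)<\theta_i(v)$. With the parent edge, $v$ causes at most
$\theta_i(v)+1\le4\psi_i(v)$ deletions.\qedhere
\end{itemize}
\end{proof}

Fix a class $a$. Let $Z_a$ be the set of $j$-dense representatives of class $a$
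that are not crowded. For $z\in Z_a$, let $\pi(z)$ be the path of $T^*$ from
$b_a(z)$ to $z$. These paths have at most $H$ edges. They are vertex-disjoint,
because each lies in its own maximal $a$-small subtree or is a single vertex that
is not $a$-small. Define
\[
\val(z)=1-[z\text{ is used}]-\frac1{H+1}\sum_{v\in\pi(z)}(\text{$0$-load of }v).
\]
For a subtree $F$ of a block, define
\[
\Phi_i(F)=\sum_{z\in Z_a:\;b_a(z)\in F}\val(z)\;-\;12\sum_{h=1}^{i}2^h\psi_h(F).
\]

\begin{lemma}\label{lem:drop}
Let $\mathcal F$ be a family of vertex-disjoint subtrees of blocks. A successful
call of level $i$, for any class, decreases $\sum_{F\in\mathcal F}\Phi_i(F)$ by
at most $3\cdot2^i$.
\end{lemma}
\begin{proof}
The call stores $2^i$ links. Each uses one representative and has at most $H+1$
vertices, so it decreases $\sum_z\val(z)$ by at most $2$. For $1\le h\le i$, the
call stores at most $2^{i-h}$ paths of level $h$, and each costs at most
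$12\cdot2^h\Lambda/c\le2^h/g$. The total is at most
$2\cdot2^i+i\cdot2^i/g\le3\cdot2^i$.
\end{proof}

\begin{lemma}\label{lem:success}
If $X$ contains a subtree $F$ of a block with $\Phi_i(F)\ge3\cdot2^i$, then
$\Build_a(i,X)$ succeeds.
\end{lemma}
\begin{proof}
We use induction on $i$. For $i=0$, some $z\in Z_a$ with $b_a(z)\in X$ has
$\val(z)>0$. Then $z$ is unused, and all $0$-loads on $\pi(z)$ are at most $H$.
So $\pi(z)$ is an admissible link.

For $i\ge1$, Lemma~\ref{lem:cut} splits $F$ into at most $1+4\psi_i(F)$
components. Their values of $\Phi_{i-1}$ sum to
\[
\Phi_i(F)+12\cdot2^i\psi_i(F)\ge3\cdot2^i\,(1+4\psi_i(F)).
\]
So some component $F'$ has $\Phi_{i-1}(F')\ge3\cdot2^i$. By
Lemma~\ref{lem:cover}(a), $F'$ lies in a set $C\in\mathcal C$.

If the loop ends before reaching $C$, the call has already succeeded. Otherwise
all earlier attempts have been undone when $C$ is tried. The first recursive call
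on $C$ succeeds by induction. By Lemma~\ref{lem:drop}, we still have
$\Phi_{i-1}(F')\ge3\cdot2^{i-1}$ afterwards. So the second call succeeds as well.
\end{proof}

We now prove Fact~\ref{f2}. Let $\mathcal Q_a$ be the set of blocks satisfying
(\ref{eq:rich}), and put $x=2^{a+g}M$. At each depth of $T^*$, at most $W/x$
vertices have $\omega\ge x$. The depth and the number of children of a vertex are
at most $H$. The block of $v_0$ belongs to $\mathcal Q_a$ only if $W/x\ge1$.
Hence $|\mathcal Q_a|\le2H^2W/x$.

Let $n_a$ be the number of groups formed in class $a$. At the start of the phase,
$\sum_{Q\in\mathcal Q_a}\Phi_g(Q)=|Z_a|$. When the last call for class $a$ fails,
Lemma~\ref{lem:success} shows that every term is below $3\cdot2^g$. Only groups
of classes $a'\ge a$ exist at that time. So Lemma~\ref{lem:drop} gives
\[
|Z_a|\le3\cdot2^g\Bigl(|\mathcal Q_a|+\sum_{a'\ge a}n_{a'}\Bigr).
\]
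Multiplying by $2^{a+1}$ and summing over the at most $2L\le2H$ classes, we get
\[
p_j-\chi\le\sum_a2^{a+1}|Z_a|\le 2H\cdot\frac{12H^2W}{M}+12\sum_{a'}n_{a'}2^{g+a'} .
\]
The first term on the right equals $24W/H^2$. The last sum is at most the total
mass of the groups. \qed

\subsection{Proof of Fact~\ref{f3}}

Let $\mu_t$ denote the masses after phase $t$. Given the past and the groups of a
phase, the expected mass of each terminal does not change. So $\mu_t(z)$ is a
martingale. For $z\ne z'$, the product of the new masses is $0$ if both lie in
one group, and the new masses are conditionally independent otherwise. Hence
\[
\E[\mu_t(z)\mu_t(z')]\le\mu_0(z)\mu_0(z').
\]

A crowded representative $z$ of class $a$ shares an $a$-small base with some
$z'\ne z$ of mass at least $2^a$. Therefore, at any time,
\begin{equation}\label{eq:crowd}
\E[\chi]\le\sum_a\sum_z\ \sum_{z'\neq z:\;b_a(z')=b_a(z)}
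\frac{\mu_0(z)\mu_0(z')}{2^a}\le\frac{2LW}{M}\le\frac{2W}{H^2}.
\end{equation}

Say that a phase of scale $j$ is \emph{useful for $z$} if it puts $z$ into a
group, and either $j=J$ or $z$ is $(j+1)$-sparse at the start of the phase. Let
$U_t$ be the total mass, at the start of phase $t$, of the representatives for
which this phase is useful. We bound $\sum_t\E[U_t]$ from both sides.

\medskip\noindent\emph{Upper bound.}
Let $N_z$ be the number of phases that are useful for $z$. Usefulness is decided
before the new representatives are drawn. So the martingale property gives
\[
\sum_t\E[U_t]=\sum_z\E[\m_P(z)N_z].
\]
We claim that $N_z\le Y$ whenever $\mu_P(z)>0$. In that case $z$ is drawn in all
its groups, and every useful phase of scale $j$ raises its class by at least
$g_j$. So there are at most $1+2L/g_J$ useful phases of scale $J$.

Now let $j<J$, and suppose that $z$ is $(j+1)$-sparse in class $a$. Let $Q$ be
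the $(j+1)$-block containing $b_a(z)$. No proper ancestor of $b_a(z)$ is
$a$-small, and $W\ge2^a$. Hence
\[
2^a/M\le\omega^+(Q)<2^{a+g_{j+1}}M .
\]
This confines $a$ to an interval of length $g_{j+1}+2\log M$ that depends only on
$Q$. The path from $v_0$ to $z$ meets at most $g_{j+1}^2$ such blocks. Each of
them accounts for at most $1+(g_{j+1}+2\log M)/g_j$ useful phases of scale $j$.
Summing over $j$ proves the claim. Thus
\begin{equation}\label{eq:up}
\sum_t\E[U_t]\le YW .
\end{equation}

\noindent\emph{Lower bound.}
Consider the state before phase $t$, and put $e=\chi+24W/H^2$. The unfinished
mass is $p_0$. Suppose $p_0>W/8$. Let $j$ be the least scale such that $j=J$ or
$p_{j+1}<p_j/24$. Then $p_j\ge24^{-J}W/8$.

This scale is drawn with probability $1/(J+1)$. In that case, Fact~\ref{f2} gives
groups of total mass at least $(p_j-e)/12$. If $j<J$, less than $p_j/24$ of this
mass is $(j+1)$-dense. In both cases $U_t\ge p_j/24-e$.

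The unfinished mass never increases. So if $f$ is the failure probability, then
$p_0>W/8$ holds before each phase with probability at least $f$. Using
(\ref{eq:crowd}), we obtain
\[
(J+1)\,\E[U_t]\ge\frac{fW}{8\cdot24^{J+1}}-\frac{26W}{H^2}.
\]
Summing over $t$ and comparing with (\ref{eq:up}) gives
\[
f\le8\cdot24^{J+1}\Bigl(\frac{(J+1)Y}{P}+\frac{26}{H^2}\Bigr)
\le\frac14+\frac{208\cdot24^{J+1}}{L^2}\le\frac12 .
\]
The last step holds for large $k$, because $J\le\sqrt{\log L}$. \qed

\subsection{Proof of Fact~\ref{f4}}\label{sec:f4}

Let $S_1,\ldots,S_R$ be the trees of the given schedules. A call in round $s+1$
has \emph{departure time} $s$, and it gives its receiver $v$ the \emph{label}
$t_i(v)=s+1$. The source has label $0$. Our first step ensures that all calls
that matter span a noticeable fraction of $T$.
\begin{itemize}
\item If $T<RL$, put $\varepsilon=1$ and call every call \emph{ordinary}.
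\item If $T\ge RL$, put $\varepsilon=\lfloor T/L\rfloor\ge R$. Calls along heavy
edges of $S_i$ are \emph{free}, and the others are \emph{ordinary}. For each
ordinary call, add $\varepsilon$ to all labels and departure times in the subtree
of its receiver.
\end{itemize}
In both cases, all labels are at most $2T$. The calls made by one vertex in $S_i$
have distinct departure times, none smaller than its label. The receiver of an
ordinary call has a label at least $\varepsilon$ after the departure time.

An arc is \emph{free} if it carries a free call in some $S_i$. At most $R$ free
arcs leave a vertex. In a round of a \emph{relaxed schedule}, an informed vertex
may make one arbitrary call and also use all its free arcs.

A relaxed schedule of length $T'$ yields a schedule of length at most $T'+2T$.
This is trivial if $T<RL$. Otherwise, take the tree of the relaxed schedule. Let
each vertex first use its heavy edge in this tree, then its free arcs, and then
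its other edges in their old order. No heavy edge is delayed, and a light edge is
delayed by at most $R+1$. The total delay is at most $(R+1)L\le2T$. So it
suffices to construct a relaxed schedule.

A \emph{dyadic interval} has the form $[x2^y\varepsilon,(x+1)2^y\varepsilon)$
with integers $x,y\ge0$. Let $I_0$ be the smallest one that contains $[0,2T]$.
Then $|I_0|\le4T$ and $|I_0|/\varepsilon\le8RL$.

An \emph{instance of order $h$} consists of a dyadic interval $I\subseteq I_0$,
subforests $F_i\subseteq S_i$ for $1\le i\le R$ with all labels in $I$, and a set
of \emph{demands}, such that
\begin{itemize}
\item[(i)] every vertex makes ordinary calls in at most $\beta^h$ of the forests;
\item[(ii)] every demand belongs to at least $\beta^{h-1}$ of the forests.
\end{itemize}
Its \emph{sources} are the roots of the components of the forests. The trees
$S_i$, the interval $I_0$ and the demands $K$ form an instance of order $d$ whose
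only source is $v_0$. Hence Fact~\ref{f4} follows from the next lemma.

\begin{lemma}\label{lem:combine}
For an instance of order $h\le d$, one can construct a relaxed schedule that
informs the demands from the sources in at most $\gamma_h|I|$ rounds, where
$\gamma_0=1$ and $\gamma_h=\nu\,(3\gamma_{h-1}+O(\beta^2\log R))$.
\end{lemma}
\begin{proof}
If $h=0$, perform all calls of all forests at their departure times, counted from
the left end of $I$. By (i), this is a relaxed schedule, and by (ii) it informs
every demand.

Let $h\ge1$. Put $m=\beta^h$ and $q=\lceil\beta^{h-2}\rceil$, so that $q\le m$
and $m/q\le\beta^2$.

\medskip\noindent\emph{Targets and trails.}
A \emph{hub} is a vertex that makes ordinary calls in more than $\beta^{h-1}$
forests. Among these forests, \emph{select} for it the $\beta^{h-1}$ in which its
label is smallest. Its ordinary calls in the other forests are \emph{launches}.
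For a demand that is not a hub, select any $\beta^{h-1}$ forests containing it.
Hubs and demands are \emph{targets}. Let $t(v)$ be the largest label of a target
$v$ in its selected forests. A launch made by $u$ departs at time $t(u)$ or
later.

Let $F_i$ be selected for $v$, and consider the path of $F_i$ from a root to $v$.
If this path has no launch, it is a \emph{trail} of \emph{root type}. Otherwise
the \emph{trail} is the part that begins with the last launch. If this launch
departs at time $s$, the \emph{type} of the trail is the smallest dyadic interval
$I'$ containing $s$ and $t(v)$. Since $t(v)\ge s+\varepsilon$, we have
$I'\subseteq I$ and $|I'|\ge2\varepsilon$, and the midpoint of $I'$ lies in
$(s,t(v)]$.

The trails of $v$ have at most $\nu\le\beta$ different types. So $q$ of them have
the same type. Keep these $q$ trails, discard the others, and give $v$ this type.

We inform the targets type by type. The root type comes first, followed by the
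intervals in increasing order of their midpoints. Suppose $u$ makes a launch with
departure time $s$ on a kept trail of type $I'$. Then $t(u)\le s$, and $s$ is
smaller than the midpoint of $I'$. So the type of $u$ comes before $I'$.

The kept trails of one type, with their launches removed, form an instance of
order $h-1$ whose demands are the targets of this type. Indeed, (i) holds because
no launch remains, and (ii) holds by the choice of $q$. For the root type, the
interval is $I$ and the sources are already informed, so $\gamma_{h-1}|I|$ rounds
suffice.

We show below that a type $I'$ can be handled in
$(3\gamma_{h-1}+O(\beta^2\log R))|I'|$ rounds. The dyadic subintervals of $I$ of
length at least $2\varepsilon$ have total length at most $(\nu-1)|I|$, so this
will prove the lemma.

\medskip\noindent\emph{Handling a type $I'$.}
Let $\hat F_i$ be the union of the kept trails of type $I'$ in $F_i$, launches
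included. Let $S$ be the set of senders of these launches. The vertices of $S$
are already informed, and every component of $\hat F_i$ has its root in $S$. All
calls of $\hat F_i$ depart and arrive within $I'$, so its components have depth
less than $|I'|$.

The instance of order $h-1$ has the interval $I'$, and its sources are the
receivers of the launches. Let $\Sigma$ be its recursive solution. Keeping only
first calls, we regard $\Sigma$ as a family of vertex-disjoint trees, each rooted
at the receiver of a launch and containing a target of type $I'$. Choose one such
target in each tree as its \emph{delegate}, and one launch entering its root.

Once all delegates are informed, $2\gamma_{h-1}|I'|$ more rounds suffice: send
the message from each delegate up to its root, and then run $\Sigma$. Performing
all chosen launches could overload $S$ by a factor $m$. We therefore first
collect the delegates into clusters of size at least $m$.

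\medskip\noindent\emph{Halving a set of delegates.}
Let $A$ be any set of delegates outside $S$. In each $\hat F_i$, mark the members
of $A$ that have a kept trail in $F_i$. If a component has an odd number of
marks, mark its root too. Pair the marked vertices of each component by
edge-disjoint paths. A pairing of minimum total length has this property. Each
$z\in A$ obtains $q$ paths. Each of them has at most $2|I'|$ vertices and leads
to $S$ or to another member of $A$.

A vertex $v$ lies on at most $\sum_i\deg_{\hat F_i}(v)$ of these paths. Its
ordinary calls contribute at most $m|I'|$ to this sum. Its parent edge and its
free call contribute at most $2$ for each forest $\hat F_i$ that contains $v$.
If $T\ge RL$, there are at most $R\le\varepsilon\le|I'|$ such forests. If $T<RL$,
then in each such forest $v$ makes an ordinary call or is the end of one of its
own kept trails, so there are at most $m+q\le2m$ of them. In both cases, the sum
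is at most $5m|I'|$.

Let each $z\in A$ take the uniform distribution on its $q$ paths. A path belongs
to at most two members of $A$, so the expected number of paths through a vertex
is at most $10\beta^2|I'|$. By Lemmas~\ref{lem:round} and~\ref{lem:route}, we can
choose one path for each $z\in A$ and route all chosen paths in $O(\beta^2|I'|)$
rounds.

Regard the chosen paths with both ends in $A$ as the edges of a graph on $A$. An
isolated vertex of this graph has a chosen path to $S$, and we discard it. A
minimal edge cover partitions the other vertices into stars with at least two
vertices. The centers of these stars form the new set $A$.

\medskip\noindent\emph{Informing the delegates.}
Start with all delegates outside $S$, and halve $\lceil\log m\rceil$ times. Each
surviving delegate has gathered a \emph{cluster} of at least $m$ delegates
through the stars, and these clusters are disjoint.

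A vertex of $S$ makes at most $m|I'|$ launches in the forests $\hat F_i$. Let
every cluster spread one unit evenly over the chosen launches of its members.
Then each vertex of $S$ carries at most $|I'|$ units. By the integrality of
flows, we can pick one launch per cluster so that each vertex of $S$ makes at
most $|I'|$ of them.

Perform these launches and run $\Sigma$. Now every cluster has an informed
member. Route the chosen paths of the halving steps from the first step to the
last. This informs all surviving delegates. Then route them from the last step to
the first. In each step, the centers inform their stars and $S$ informs the
discarded vertices. So all delegates are informed.

This takes $|I'|+\gamma_{h-1}|I'|+O(\beta^2|I'|\log m)$ rounds. Adding the final
$2\gamma_{h-1}|I'|$ rounds gives the required bound.
\end{proof}

The recurrence gives $\gamma_d=O(\beta^2(3\nu)^d\log R)$, which completes the
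proof of Fact~\ref{f4}. \qed

\section{Time complexity}\label{sec:time}

We first count the calls generated by $\Build_a(i,X)$, including those that are
undone. Let $N(i,X)$ be their number, and assume $X\neq\emptyset$. Then
$N(0,X)=1$ and $N(i,X)\le1+2\sum_{C\in\mathcal C}N(i-1,C)$. By induction and
Lemma~\ref{lem:cover}(c),
\[
N(i,X)\le(i+1)\,(2n^{1/g})^i\,|X|^2 .
\]
Since $2^g\le k$, a call $\Build_a(g,V)$ generates at most $(g+1)kn^3$ calls.
Each does polynomial work of its own. A phase makes at most $k+2L$ calls of level
$g$, and there are $P=O(L)$ phases. So Algorithm~\ref{alg:main} runs in
polynomial time.

In Lemma~\ref{lem:combine}, an instance creates at most $8RL$ instances of the
next lower order. The total number of instances is at most
$(d+1)(8RL)^d=2^{O((\log L)^{3/2})}$, which is $O(k)$. Each needs polynomial
time.

Finally, $\OPT$ is unknown, so we try all powers of two $H$ with
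$L\le H\le\min\{2n,2^{L^{1/3}}\}$. We allow $O(\log n)$ attempts for each
required run of Algorithm~\ref{alg:main} and each use of Lemma~\ref{lem:route}.
A value of $H$ is abandoned if all attempts at one such step fail. We output the
shortest schedule found, including the one given by Lemma~\ref{lem:ek} for all of
$K$. The output is always valid, and with probability at least $1-1/n$ the
correct value of $H$ is not abandoned. Together with Lemma~\ref{lem:postal}, this
completes the proof of Theorem~\ref{thm:main}.

\section{Conclusion}\label{sec:con}

We have shown that multicast and broadcast times in arbitrary undirected
networks, under the telephone model and the postal model, can be approximated in
randomized polynomial time within a factor $(\log k)^{2/3+o(1)}$. The result is
asymptotic, and we have not optimized the constants.

The exponent comes from balancing $L/g$ phases against the factor $g^2$ paid for
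a core. One factor $g$ is the depth of the recursion, and the other is the
capacity $c$ needed in Lemma~\ref{lem:drop}. We do not know whether either can be
removed. It would also be interesting to derandomize the algorithm, to allow
vertex-dependent connection times as in~\cite{BGNS}, and to treat the regret
criterion of~\cite{TLC} on general networks.

\end{document}
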